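# PLURISUBHARMONIC WEIGHTS AND THE EXACT ORDER OF SUBELLIPTICITY OF THE $\bar\partial$-NEUMANN PROBLEM ON LIPSCHITZ DOMAINS

Claude

*Autonomous unpublished manuscript*

*1. Introduction*

Straube [15] proved that near a Lipschitz boundary point, a bounded plurisubharmonic function whose Hessian grows like $\delta^{-2\varepsilon}$ gives a subelliptic estimate of order $\varepsilon$. Recently, Sarkar [14] removed the boundary regularity from this criterion, and Wang, Yuan, and Zhang [17] showed that compactness of the $\bar\partial$-Neumann operator does not force the existence of bounded functions with large Hessians. On smooth domains, Khanh and Zampieri [9] had recovered such functions from a subelliptic estimate, with a loss in the exponent. (Section 5 compares these results with ours.)

This paper determines how closely the estimate and the functions are tied to each other near a Lipschitz boundary point. A family of weights in the sense of Catlin [4], with Hessians $t^{-2\varepsilon}$ on the strips $\{\delta<t\}$, gives the estimate of order exactly $\varepsilon$. Conversely, that estimate produces weights with Hessians $t^{-2\varepsilon}(\log 1/t)^{2\varepsilon-1}$ (Theorem 1). The power of the logarithm cannot be improved (Theorem 2). Thus the sufficient condition in [15] is also necessary for subellipticity, and it computes the supremum of the orders (Corollary 3). Another consequence is that subellipticity passes to arbitrary finite intersections (Corollary 4).

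Pseudodifferential operators and Sobolev estimates of high order are not available on a Lipschitz boundary. We use instead the dilations of a star-shaped piece of the domain, which form a contraction semigroup commuting with $\bar\partial$. For sufficiency, Kato's theorem on accretive operators and a square function estimate add up the contributions of the strips without loss. For necessity, we show that the holomorphic function representing the $m$-th radial Taylor coefficient at a point concentrates near the boundary, and hence, by the subelliptic estimate, near that point. The logarithm of its norm then has a large Hessian, and an average over $m$ comparable to $\log 1/t$ gives the weights.

*2. Statement of results*

Throughout, $\Omega$ is a bounded pseudoconvex domain in $\mathbb C^n$, $n\ge2$, $P$ is a boundary point, and $\delta=\delta_\Omega$ is the distance to the boundary. We call $\Omega$ Lipschitz near $P$ if near $P$ it is the region below the graph of a Lipschitz function. The $L^2$-norm is $\|\cdot\|$, and $\|\cdot\|_{\nu,G}$ is the quotient norm on the restrictions of $W^\nu(\mathbb C^n)$ to $G$. For $1\le q\le n$, let $\mathcal D_q(\Omega)$ be the space of $(0,q)$-forms in $\operatorname{dom}\bar\partial\cap\operatorname{dom}\bar\partial^*$, let $Q(u)=\|\bar\partial u\|^2+\|\bar\partial^*u\|^2$, and let $N_q$ be the $\bar\partial$-Neumann operator. See [16] for background.

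A subelliptic estimate of order $\varepsilon$ holds near $P$ in degree $q$ if, for some neighborhood $V$ of $P$,

$$\|u\|^2_{\varepsilon,V\cap\Omega}\le CQ(u),\qquad u\in\mathcal D_q(\Omega).\tag{1}$$

Write $H_\lambda(\xi)=\sum\lambda_{j\bar k}\xi_j\bar\xi_k$, and let $H_\lambda\ge M$ mean $dd^c\lambda\ge M\,dd^c|z|^2$ as currents. We say that $\Omega$ has *weights of rate $M(t)$ at $P$* if there are a neighborhood $U$ of $P$ and $c>0$ such that for every small $t>0$ there is a plurisubharmonic function $\lambda_t$ on $U\cap\Omega$ with

$$0\le\lambda_t\le1,\qquad H_{\lambda_t}\ge cM(t)\ \text{ on }U\cap\Omega\cap\{\delta<t\}.\tag{2}$$

**Theorem 1.** *Let $\Omega$ be Lipschitz near $P$, and let $0<\varepsilon<1/2$.*

(i) *If $\Omega$ has weights of rate $t^{-2\varepsilon}$ at $P$, then there is a neighborhood $V$ of $P$ such that, for $1\le q\le n$, (1) holds and*

$$\|N_qf\|_{\nu,V\cap\Omega}\le C_\nu\|f\|\qquad\text{whenever }0\le\nu\le2\varepsilon,\ \nu<1/2.\tag{3}$$

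(ii) *If a subelliptic estimate of order $\varepsilon$ holds near $P$ in degree $1$, then $\Omega$ has weights at $P$ of rate*

$$t^{-2\varepsilon}(\log1/t)^{2\varepsilon-1}.\tag{4}$$

*Remark 1:* Theorem 1 of [15] assumes (2), with $M(t)=t^{-2\varepsilon}$, for a function independent of $t$, and it gives (3) for $\nu=\varepsilon$. So (i) has a weaker hypothesis and a stronger conclusion. Starting from a family, [15] obtains only the orders below $\varepsilon$.

The logarithm in (4) cannot be removed, or replaced by anything better.

**Theorem 2.** *For each $0<\varepsilon<1/2$ there is a bounded pseudoconvex domain in $\mathbb C^3$, Lipschitz near a boundary point $P$, with the following properties. A subelliptic estimate of order $\varepsilon$ holds near $P$ in all degrees $q\geq1$, and if there are weights of rate $M(t)$ at $P$, then $M(t)=O\big(t^{-2\varepsilon}(\log1/t)^{2\varepsilon-1}\big)$.*

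For a single function, Theorem 1 gives the following converse to [15].

**Corollary 3.** *Under the hypotheses of Theorem 1 (ii), there is a bounded plurisubharmonic function $\lambda$ on $\Omega$ near $P$ with $H_\lambda\ge c\,\delta^{-2\varepsilon}(\log1/\delta)^{-2}$. Consequently, near a Lipschitz boundary point, the set of $\varepsilon\in[0,1/2)$ for which (1) holds in degree $1$ has the same supremum as the set of those for which some bounded plurisubharmonic function satisfies $H_\lambda\ge c\,\delta^{-2\varepsilon}$.*

Theorem 2 of [15] concerns transversal intersections of smooth domains of finite type. In the next result the pieces need not be smooth or transversal, and the intersection need not be Lipschitz.

**Corollary 4.** *Suppose that $\Omega$ coincides near $P$ with $\Omega_1\cap\dots\cap\Omega_m$. Assume that each $\Omega_j$ is a bounded pseudoconvex domain, is Lipschitz near $P\in b\Omega_j$, and satisfies a subelliptic estimate of order $\varepsilon\in(0,1/2)$ near $P$ in degree $1$. Then $\Omega$ satisfies subelliptic estimates of every order $\varepsilon'<\varepsilon$ near $P$, in all degrees $q\ge1$.*

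*3. Proof of Theorem 1*

The positive constants $c$ and $C$ may vary from line to line. They do not depend on the forms, or on the parameters $t,s,m,w$ below.

*Preliminaries.* Let $G$ be a bounded pseudoconvex open set and $u\in\mathcal D_q(G)$, $q\ge1$. Let $\lambda$ be plurisubharmonic on $G$, with $0\le\lambda\le1$ and $H_\lambda\ge M$ for a lower semicontinuous function $M\ge0$. Then

$$\|u\|^2+\sum_{j,J}\Big\|\frac{\partial u_J}{\partial\bar z_j}\Big\|^2+\int_GM|u|^2\le CQ(u),\tag{5}$$

where $C$ depends only on $n$ and the diameter of $G$. This is the basic estimate of Hörmander and Catlin, carried over to nonsmooth domains by the regularization in [15], section 3; see also [16], Corollary 2.13.

For $0<t\le1$, take $\chi_t\in C_0^\infty(G)$ with $0\le\chi_t\le1$, $\chi_t=1$ on $\{\delta_G\ge t\}$, and $|\nabla\chi_t|\le C/t$. On compactly supported forms, $Q$ is a multiple of the Dirichlet integral. Hence

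$$\|(1-\chi_t)u\|^2+t^2\|\chi_tu\|_{W^1}^2\le C\int_{\{\delta_G<t\}}|u|^2+Ct^2Q(u).\tag{6}$$

Extend $u$ by zero, integrate (6) against $t^{-2\nu-1}dt$, and use $W^\nu=(L^2,W^1)_{\nu,2}$ on $\mathbb C^n$. This gives (compare [14])

$$\|u\|_{\nu,G}^2\le C\int_G\delta_G^{-2\nu}|u|^2+CQ(u),\qquad0<\nu<1.\tag{7}$$

Next we localize. Choose orthonormal real coordinates $(x,y)\in\mathbb R^{2n-1}\times\mathbb R$ centered at $P$ in which $\Omega=\{y<h(x)\}$ near $P$, where $h$ has Lipschitz constant at most $\Lambda$, $\Lambda\ge1$. Put

$$\rho=\frac{|x|^2}{r^2}+\frac{y^2}{(8\Lambda r)^2}-1,\qquad B=\{\rho<0\},\qquad D=\Omega\cap B.$$

We take $r$ so small that $\overline B$ lies in the neighborhood given by the hypothesis of (i) or (ii), and that $\delta_\Omega$ is comparable to $h(x)-y$ on $D$. Note that $\delta_D=\min(\delta_\Omega,\delta_B)$. Multiplication by $\chi\in C_0^\infty(B)$ maps $\mathcal D_q(\Omega)$ and $\mathcal D_q(D)$ into each other, with $Q(\chi u)\le C_\chi Q(u)$. Since $\rho$ is strictly convex, (5) with $\lambda=e^{\rho/t}$ gives

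$$\int_{D\cap\{\delta_B<t\}}|u|^2\le Ct\,Q(u),\qquad u\in\mathcal D_q(D).\tag{8}$$

The set $D$ is star-shaped with respect to every point $a=(a',a'')$ within $r/4$ of $O=(0,-4\Lambda r)$. Indeed, $a\in B$, and for $(x,y)\in D$ and $0<\theta\le1$,

$$h((1-\theta)x+\theta a')\ge(1-\theta)h(x)-\tfrac94\theta\Lambda r>(1-\theta)y+\theta a''.$$

Move the origin to any point within $b=r/8$ of $O$, and let $R=\sup_D|z|$. Then $D$ is star-shaped with respect to every point of the ball $\mathbb B(0,b)$. For $0<\theta\le1$ it follows that

$$\mathbb B((1-\theta)z,\theta b)\subset D\quad(z\in\overline D),\qquad\mathbb B((1+\theta)z,\theta b)\cap D=\emptyset\quad(z\notin D).\tag{9}$$

Let $d$ be $1$ minus the Minkowski functional of $D$. Thus $z/(1-d(z))\in bD$ for $z\in D\setminus\{0\}$, and

$$b\,d\le\delta_D\le R\,d\quad\text{on }D.\tag{10}$$

Let $K$ be the kernel of $\bar\partial$ in $\bigoplus_qL^2_{(0,q)}(D)$, and let $\Pi$ be the orthogonal projection onto $K$. Let $S:K\to K^\perp$ be the canonical solution operator, set equal to zero on functions. It is bounded by Hörmander's theorem. For $g\in K^\perp$, the form $S^*g$ is closed and satisfies $\bar\partial^*S^*g=g$, so $Q(S^*g)=\|g\|^2$. Moreover,

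$$u=S\bar\partial u+S^*\bar\partial^*u,\qquad u\in\mathcal D_q(D),\ q\ge1.\tag{11}$$

For $s\ge0$, let $T_su$ be $e^{-(n+1)s}$ times the pullback of $u$ under $z\mapsto e^{-s}z$. This strongly continuous semigroup commutes with $\bar\partial$, and on $(0,q)$-forms

$$\|T_su\|^2=e^{-2(q+1)s}\int_{e^{-s}D}|u|^2.\tag{12}$$

Denote its generator by $-A$. The coefficients of $T_s^*u$ are $e^{(n-1-q)s}u_J(e^sz)$, with $u$ extended by zero. So $T_s^*u$ vanishes off $e^{-s}D$, and $W_0^1(D)$ embeds continuously in $\operatorname{dom}A^*$.

*Proof of (i).* We use three facts about an operator $\Gamma$ on a Hilbert space $\mathcal X$ such that $-\Gamma$ generates a strongly continuous semigroup with norms at most $e^{-s}$. They are due to Kato [7] and McIntosh [10]; see also [5], Chapter 7.

(a) For $0\le\sigma<1/2$, $\operatorname{dom}\Gamma^\sigma=\operatorname{dom}\Gamma^{*\sigma}$, with equivalent norms.

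(b) For $0<\sigma<1$, $\operatorname{dom}\Gamma^\sigma=(\mathcal X,\operatorname{dom}\Gamma)_{\sigma,2}$.

(c) If $\psi(x)=x^\alpha(1+x)^{-\beta}$ with $0<\alpha<\beta$, then $\int_0^\infty\|\psi(t\Gamma)u\|^2\,dt/t$ is comparable to $\|u\|^2$.

A bounded operator that intertwines two such semigroups also intertwines the resolvents and the negative powers of their generators. It therefore maps the domains of the positive powers boundedly into one another.

Let $-A_1$ generate $T_s|_K$, and let $-A_2$ generate $(1-\Pi)T_s|_{K^\perp}$. The adjoint semigroups are $\Pi T_s^*|_K$ and $T_s^*|_{K^\perp}$. Hence the inclusion of $K$ intertwines $A_1$ with $A$, and $\Pi$ intertwines $A^*$ with $A_1^*$. Likewise, $1-\Pi$ intertwines $A$ with $A_2$, and the inclusion of $K^\perp$ intertwines $A_2^*$ with $A^*$. By (a), we get a topological direct sum

$$X^\sigma:=\operatorname{dom}A^\sigma=\operatorname{dom}A_1^\sigma\oplus\operatorname{dom}A_2^\sigma,\qquad0\le\sigma<1/2.\tag{13}$$

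Multiplication by functions in $C^\infty(\mathbb C^n)$ preserves $\operatorname{dom}A$, and so by (b) it preserves $X^\sigma$. Also, $\|v-T_s^*v\|\le\min(2\|v\|,s\|A^*v\|)$, and $T_s^*u$ vanishes on $\{\delta_D<cs\}$ for $s\le1$. Thus (a) and (b) give, for $0<\sigma<1/2$,

$$\int_D\delta_D^{-2\sigma}|u|^2\le C\|u\|^2+C\int_0^1s^{-2\sigma}\|u-T_s^*u\|^2\frac{ds}s\le C\|u\|_{X^\sigma}^2.\tag{14}$$

Now we use the weights. By (2), (5), and (8), $\int_{\{\delta_D<t\}}|u|^2\le Ct^{2\varepsilon}Q(u)$ for $u\in\mathcal D_q(D)$, $q\ge1$, and all $t>0$. Let $\psi(x)=x(1+x)^{-2}$, so that $\|\psi(tA^*)v\|\le C\min(\|v\|,t\|A^*v\|)$. Apply this to the two pieces of $u=S^*g$ in (6), and then apply $\Pi$. The result is

$$\|\psi(tA_1^*)S^*g\|\le Ct^\varepsilon\|g\|,\qquad g\in K^\perp,\ t>0.\tag{15}$$

(For $t>1$ this is trivial.) Because $T_s$ commutes with $\bar\partial$, $S$ intertwines $A_1$ with $A_2$, and so $S^*$ intertwines $A_2^*$ with $A_1^*$. For $g\in\operatorname{dom}A_2^*$, we use (c) for $x^{-\varepsilon}\psi(x)^2$, then (15), and then (c) for $\psi$:

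$$\|A_1^{*\varepsilon}S^*g\|^2\le C\int_0^\infty t^{-2\varepsilon}\|\psi(tA_1^*)S^*\psi(tA_2^*)g\|^2\frac{dt}t\le C\int_0^\infty\|\psi(tA_2^*)g\|^2\frac{dt}t\le C\|g\|^2.$$

So $A_1^{*\varepsilon}S^*$ extends to a bounded operator $E$ intertwining $A_2^*$ with $A_1^*$. We have $S^*=(A_1^*)^{-\varepsilon}E=E(A_2^*)^{-\varepsilon}$, and hence $S=A_2^{-\varepsilon}E^*$. In view of (a) and (13),

$$S\Pi\ \text{ and }\ S^*(1-\Pi)\ \text{ map }X^\sigma\text{ boundedly into }X^{\sigma+\varepsilon}\quad\text{if }\sigma\ge0,\ \sigma+\varepsilon<1/2.\tag{16}$$

For $u\in\mathcal D_q(\Omega)$ and $\chi\in C_0^\infty(B)$, (11) and (16) give

$$\|\chi u\|_{X^\varepsilon}^2\le C_\chi Q(u).\tag{17}$$

Taking $\chi=1$ near $P$ and using (14) and (7), we obtain (1).

For (3) we may assume $\nu\ge\varepsilon$. Let $u=N_qf$. Then $\bar\partial u$ is in $\mathcal D_{q+1}(\Omega)$ (or is zero), with $Q(\bar\partial u)\le\|f\|^2$. By (17), the three forms $\chi\bar\partial u$, $\bar\partial\chi\wedge u$, and $v=[\bar\partial^*,\chi]u$ have $X^\varepsilon$-norms at most $C\|f\|$. The same then holds for $\bar\partial(\chi u)$. Since $\bar\partial^*(\chi u)=\chi\bar\partial^*u+v$ lies in $K^\perp$,

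$$\bar\partial^*(\chi u)=S\bar\partial(\chi\bar\partial^*u)+(1-\Pi)v.$$

Here $\|\bar\partial(\chi\bar\partial^*u)\|\le C\|f\|$, so (13) and (16) give the same bound for $\bar\partial^*(\chi u)$. Now (11) and (16), with $\sigma=\nu-\varepsilon\le\varepsilon$, yield $\|\chi u\|_{X^\nu}\le C\|f\|$. Together with (14) and (7), this proves (3).

*Proof of (ii).* From here on we work in the Bergman space $\mathcal H$ of $D$. The symbols $T_s$ and $A$ denote the restrictions to $\mathcal H$, and their adjoints are taken in $\mathcal H$. Thus $Af=\sum z_j\,\partial f/\partial z_j+(n+1)f$.

*Step 1: two inequalities on $\mathcal H$.* For $\varepsilon<1/2$, Hardy's inequality states that $\int_{\mathbb R}|y|^{-2\varepsilon}|f|^2\le C\|f\|^2_{W^\varepsilon(\mathbb R)}$. Applied on vertical lines, it turns (1) into $\int_D\delta_\Omega^{-2\varepsilon}|u|^2\le CQ(u)$ for $u\in\mathcal D_1(\Omega)$. After a cut-off we get, for each $\eta>0$,

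$$\int_{D\cap\{\delta_B\ge\eta\}}\delta_D^{-2\varepsilon}|u|^2\le C_\eta Q(u),\qquad u\in\mathcal D_1(D).$$

For $k\in\mathcal H$, put $v=(1-\Pi)(\bar z_jk)=S(k\,d\bar z_j)$ and $u=S^*v$. Then $\|v\|^2=Q(u)=(k\,d\bar z_j,u)$. Split this integral at $\delta_B=\eta$, and use (8) on the part where $\delta_B<\eta$. We find, with $C$ independent of $\eta$,

$$\|(1-\Pi)(\bar z_jk)\|\le C_\eta\|\delta_D^\varepsilon k\|+C\eta^{1/2}\|k\|_{L^2(D\cap\{\delta_B<\eta\})}.\tag{18}$$

The second inequality uses only the Lipschitz condition. By (9), $e^{-s}D\subset D$ for all complex $s$ with $R|\operatorname{Im}s|\le b\operatorname{Re}s$. So $T_s$ extends to a holomorphic contraction semigroup in this sector, and $\|A^*T_s^*\|\le C/s$ for $s>0$. Differentiating $\|T_s^*g\|^2\le\|g\|^2$ at $s=0$ along rays shows that $|\operatorname{Im}(A^*g,g)|\le C\operatorname{Re}(A^*g,g)$ on $\operatorname{dom}A^*$. The Schwarz inequality for sectorial forms ([8], VI.1.2) then gives

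$$|(A^*g,g')|^2\le C\operatorname{Re}(A^*g,g)\operatorname{Re}(A^*g',g').$$

Take $g'=T_s^*f$ and the supremum over $\|f\|\le1$:

$$\|T_sA^*g\|^2\le Cs^{-1}\|A^*g\|\,\|g\|,\qquad g\in\operatorname{dom}A^*,\ s>0.\tag{19}$$

*Step 2: concentration.* For $w\in D$ and $f\in\mathcal H$, expand

$$f((1+\zeta)w)=\sum_{m\ge0}c_m(f,w)\,\zeta^m.$$

Let $F_m\in\mathcal H$ represent the functional $c_m(\cdot,w)$, and put $a_m(w)=\|F_m\|$. Testing on polynomials shows that $a_m(w)>0$ for $w\ne0$. For $m\ge1$ and a linear function $l$, comparison of coefficients gives

$$c_m(lf,w)=l(w)\,(c_m+c_{m-1})(f,w),\qquad c_{m-1}(Af,w)=\big(mc_m+(m+n)c_{m-1}\big)(f,w).\tag{20}$$

The second identity shows that $F_{m-1}\in\operatorname{dom}A^*$ and $A^*F_{m-1}=mF_m+(m+n)F_{m-1}$.

Let $r_0=\delta_B(P)/4$. Fix $w\ne0$ with $\delta_B(w)>2r_0$, and fix $m\ge2$. Set

$$\kappa_m=a_{m-1}/a_m,\qquad\theta=\kappa_m/m,\qquad k=F_m/a_m.$$

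Suppose for now that $\kappa_m\le1/m$, so that $\kappa_m^2\le\theta\le1$. With $g=F_{m-1}/a_m$ we have

$$k=\frac1mA^*g-\frac{m+n}m\,g,\qquad\|g\|=\kappa_m,\qquad\|A^*g\|\le Cm.$$

By (10), (12), and (19), for $0<s\le1$,

$$\int_{\{\delta_D>Rs\}}|k|^2\le C\|T_sk\|^2\le C(\theta/s+\kappa_m^2)\le C\theta/s.$$

The left side is also at most $1$. Since $2\varepsilon<1$, it follows that

$$\|\delta_D^\varepsilon k\|^2\le C\int_0^1s^{2\varepsilon-1}\min(1,\theta/s)\,ds\le C\theta^{2\varepsilon}.\tag{21}$$

Let $Y=\big\||z-w|\,k\big\|$. By (20), $(f,(\bar z_j-\bar w_j)k)=w_j\,c_{m-1}(f,w)/a_m$ for $f\in\mathcal H$. Hence $\|\Pi((\bar z_j-\bar w_j)k)\|\le R\kappa_m\le R\theta^\varepsilon$. The orthogonal component is $(1-\Pi)(\bar z_jk)$, which is estimated by (18). For $\eta<r_0$ we have $|z-w|\ge r_0$ on $\{\delta_B<\eta\}$. So (18) and (21) give

$$Y\le C_\eta\theta^\varepsilon+C\eta^{1/2}r_0^{-1}Y.$$

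Fixing $\eta$ small enough, we conclude that

$$Y\le C\theta^\varepsilon.\tag{22}$$

*Step 3: the Hessian of $\log a_m^2$.* The map $\gamma:w\mapsto c_m(\cdot,w)$ is holomorphic with values in the dual of $\mathcal H$, and $a_m=\|\gamma\|$. So $\log a_m^2$ is plurisubharmonic, and its Hessian on $\xi$ equals $a_m^{-2}\operatorname{dist}(\partial_\xi\gamma,\mathbb C\gamma)^2$. In particular,

$$H_{\log a_m^2}(\xi)\ge\frac{|\partial_\xi c_m(f,w)|^2}{a_m^2\|f\|^2}\qquad\text{if }c_m(f,w)=0,\ f\neq0.$$

Let $\xi^\perp$ be the component of $\xi$ orthogonal to $\mathbb Cw$. Choose a linear function $l$ of norm one with $l(w)=0$ and $|l(\xi)|=|\xi^\perp|$, and take $f=lk$. Then $\|f\|\le Y$. By (20), $c_m(f,w)=0$ and

$$|\partial_\xi c_m(f,w)|=|\xi^\perp|\,|(c_m+c_{m-1})(k,w)|\ge|\xi^\perp|(a_m-a_{m-1})\ge\tfrac12|\xi^\perp|\,a_m.$$

With (22), this proves

$$H_{\log a_m^2}(\xi)\ge c\,\big((m/\kappa_m)^{2\varepsilon}-m^{4\varepsilon}\big)\,|\xi^\perp|^2.\tag{23}$$

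If $\kappa_m>1/m$, the right side of (23) is nonpositive. So (23) holds for all $m\ge2$, without the restriction on $\kappa_m$.

*Step 4: averaging over $m$.* Write $d=d(w)$. We claim that

$$a_m(w)\le Cd^{-n}\Big(\frac{2R}{bd}\Big)^m,\qquad\text{and}\qquad a_m(w)\ge c\,(4d)^{-m}\ \text{ if }d\le1/2.\tag{24}$$

For $|\zeta|\le bd/2R$, (10) gives $\delta_D((1+\zeta)w)\ge bd/2$, so $|f((1+\zeta)w)|\le Cd^{-n}\|f\|$. Cauchy's estimates now give the upper bound.

For the lower bound, let $\zeta_0=2d/(1-d)\le4d$. By (9), the point $(1+\zeta_0)w=(1+d)w/(1-d)$ has distance at least $bd$ from $D$. Thus the function $(1+\zeta)w\mapsto\zeta_0/(\zeta_0-\zeta)$ is holomorphic on $D\cap\mathbb Cw$ and bounded by $4R/b$. By the Ohsawa–Takegoshi theorem [13], a square integrable holomorphic function on such a slice extends to $\mathcal H$, with a constant depending only on $n$ and the diameter of $D$. The extension $f$ satisfies $\|f\|\le C$ and $c_m(f,w)=\zeta_0^{-m}$. This proves (24).

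Given a small $t>0$, let $L=\lceil\log1/t\rceil$ and $C_1=1+1/b$. For $m\le2L$, (24) gives $t^ma_m\le C^L$ on $\{d\ge t\}$, and $t^ma_m\ge C^{-L}$ on the layer $\Sigma=\{t\le d\le C_1t\}$. Therefore the plurisubharmonic function

$$\Psi=\frac1{L^2}\sum_{m=L+1}^{2L}\log(t^ma_m)^2$$

satisfies $\Psi\le C_2$ on $\{d\ge t\}$ and $\Psi\ge-C_2$ on $\Sigma$, with $C_2$ independent of $t$. On $\Sigma$ we also have

$$\prod_{m=L+1}^{2L}\kappa_m=\frac{a_L}{a_{2L}}\le(Ct)^L.$$

By the inequality between the arithmetic and geometric means, the average of $(m/\kappa_m)^{2\varepsilon}$ over $L<m\le2L$ is at least $c(L/t)^{2\varepsilon}$. For small $t$ this dominates $(2L)^{4\varepsilon}$. Summing (23), we obtain

$$H_\Psi(\xi)\ge c\,t^{-2\varepsilon}L^{2\varepsilon-1}|\xi^\perp|^2\qquad\text{on }\Sigma\cap\{\delta_B>2r_0\}.$$

Now put $\lambda_t(z)=\exp\big(\Psi((1-t)z)-C_2\big)$ for $z\in D$. Since $d((1-t)z)=t+(1-t)d(z)$, this function is plurisubharmonic with values in $[0,1]$. Moreover, $(1-t)z\in\Sigma$ when $\delta_\Omega(z)<t$. So at such points $z$, in a fixed neighborhood of $P$,

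$$H_{\lambda_t}(\xi)\ge c\,t^{-2\varepsilon}L^{2\varepsilon-1}|\xi^\perp|^2,$$

where $\xi^\perp$ is the component of $\xi$ orthogonal to the complex line through $z$ and the origin.

Finally, recall that the origin could be any point within $b$ of $O$. Carry out the construction for two such points that do not lie on a complex line with $P$. For $z$ near $P$, the two quantities $|\xi^\perp|^2$ add up to at least $c|\xi|^2$. The mean of the two functions $\lambda_t$ thus satisfies (2) with the rate (4). Theorem 1 is proved.

*4. Remaining proofs*

*Proof of Theorem 2.* The example is a Hartogs domain over a base in $\mathbb C^2$ that contains large discs close to its boundary. The discs limit the weights. The estimate comes from the rapid shrinking of the fibers along the discs, a mechanism used for compactness in [17].

Let $\gamma=\frac1{2\varepsilon}-1>0$ and $\eta=8^{-\gamma}/4$. For $z\in\mathbb C$ with $|z|<e^{-2}$ and for $\tau>0$, put

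$$p=\frac{|z|^2}{\log|z|^{-2}},\qquad h=|z|^2p^\gamma,\qquad\sigma=\tau^{-2\varepsilon}+p,\qquad\varphi=\frac{|z|^2}\sigma.$$

These functions are $C^2$. Differentiation gives $|zp_z|\le2p$, $|z|^2p_{z\bar z}\le2p$, and $h_{z\bar z}\ge p^\gamma$. Consequently

$$\varphi_{z\bar z}=\varphi\Big(\Big|\frac1z-\frac{p_z}\sigma\Big|^2+\Big|\frac{p_z}\sigma\Big|^2-\frac{p_{z\bar z}}\sigma\Big)\ge\frac1\sigma\Big(\frac12-\frac{2p}\sigma\Big).$$

If $p\le\tau^{-2\varepsilon}/8$, the right side is at least $\tau^{2\varepsilon}/5$. Otherwise it is at least $-2\tau^{2\varepsilon}$, while $\tau h_{z\bar z}\ge8^{-\gamma}\tau^{2\varepsilon}$. In both cases

$$(\eta\varphi+\tau h)_{z\bar z}\ge\eta\,\tau^{2\varepsilon}/5.\tag{25}$$

The function $\varphi$ is nondecreasing and concave in $\tau$, and $\tau\varphi_\tau=2\varepsilon\varphi\,\tau^{-2\varepsilon}/\sigma\le\varphi$. Differentiating further, we find $\tau^2|\varphi_{\tau\tau}|\le C\varphi$ and $|\varphi_z|+\tau|\varphi_{z\tau}|\le C\varphi/|z|$. Also $\varphi\le\min(|z|^2\tau^{2\varepsilon},\log|z|^{-2})$. So for $\tau\ge e$,

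$$\varphi\le\log\tau,\qquad\tau^2|\varphi_{\tau\tau}|\le C\log\tau,\qquad|\varphi_z|^2+\tau^2|\varphi_{z\tau}|^2\le C\tau^{2\varepsilon}\log\tau.\tag{26}$$

For $(z,\zeta)\in\mathbb C^2$, write $y=\operatorname{Re}\zeta-h(z)$. The base is the pseudoconvex domain $G=\{|z|<e^{-2},\ |\zeta|<e^{-2},\ y>0\}$. On $G$ define

$$\psi=\max_{\tau>0}\Phi,\qquad\Phi=\log\tau+\eta\varphi(z,\tau)-\tau y.$$

The maximum is attained at the unique solution $\tau=\tau(z,y)$ of

$$y=1/\tau+\eta\varphi_\tau,\tag{27}$$

and from now on $\tau$ denotes this solution. Since $\Phi_{\tau\tau}<0$, both $\tau$ and $\psi$ are $C^2$. By (27), $\tau\ge1/y>e$. Because $\varphi_\tau$ is nonincreasing in $\tau$, $1/\tau$ is an increasing function of $y$ with Lipschitz constant at most $1$. From $\psi=\log\tau-1+\eta(\varphi-\tau\varphi_\tau)$ we get

$$\log\tau-1\le\psi\le2\log\tau.\tag{28}$$

Take the derivatives of $\Phi$ at fixed $\tau$, and set $\omega=\partial\Phi_\tau=(\eta\varphi_{z\tau}+h_z)\,dz-\frac12d\zeta$. Implicit differentiation gives

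$$\partial\psi=\tau\omega+\eta(\varphi_z-\tau\varphi_{z\tau})\,dz,\qquad H_\psi=H_\Phi+\frac{|\omega|^2}{|\Phi_{\tau\tau}|}\ge c\Big(\tau^{2\varepsilon}|dz|^2+\frac{\tau^2}{\log\tau}|\omega|^2\Big),$$

where we used (25) and (26). The coefficient of $dz$ in $\omega$ is bounded. Hence, as Hermitian forms,

$$H_\psi\ge c\,\tau^{2\varepsilon}(|dz|^2+|d\zeta|^2),\qquad|\partial\psi|^2\le C(\log\tau)H_\psi.\tag{29}$$

In particular $\psi$ is plurisubharmonic, and

$$\Omega=\{(z,\zeta,w)\in G\times\mathbb C:\ \lambda:=|w|^2e^\psi<1\}$$

is a bounded pseudoconvex domain. We take $P=0$.

The fibers have radius $\rho(z,y)=e^{-\psi/2}$. As a function of $(z,y)$, $\psi$ satisfies $\psi_y=-\tau$ and $\psi_z=\eta\varphi_z$. By (26) and (28),

$$\rho^2\le e/\tau\le ey,\qquad\rho_y=\tau\rho/2\ge1/2,\qquad|\rho_z|\le C\rho_y.$$

So the inverse $g(z,\cdot)$ of $\rho(z,\cdot)$, with $g(z,0)=0$, is Lipschitz in both variables. Near $0$ we have $\Omega=\{\operatorname{Re}\zeta>h(z)+g(z,|w|)\}$. Thus $\Omega$ is Lipschitz near $0$, and $\delta$ is comparable there to $d=y-g(z,|w|)$.

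We claim that, near $0$,

$$1-\lambda\le2\tau d.\tag{30}$$

This is clear if $d\ge1/(2\tau)$. Otherwise $y-d>0$, and $\tau(z,y')\le2\tau(z,y)$ for $y-d\le y'\le y$, by the Lipschitz bound on $1/\tau$. Then $1-\lambda\le-\log\lambda=\int_{y-d}^y\tau(z,y')\,dy'\le2\tau d$.

Next, $H_\lambda=e^\psi|dw+w\,\partial\psi|^2+\lambda H_\psi$. By (28) and (29),

$$|dw|^2\le2|dw+w\,\partial\psi|^2+2|w|^2|\partial\psi|^2\le Ce^{-\psi}(\log\tau)H_\lambda\le C\tau^{-2\varepsilon}H_\lambda.$$

Together with (29), this shows that $H_\lambda\ge c\,\tau^{2\varepsilon}$ where $\lambda>1/4$. Apply (5) to the plurisubharmonic function $1-(1-\lambda)^{1-2\varepsilon}$, whose Hessian is at least $(1-2\varepsilon)(1-\lambda)^{-2\varepsilon}H_\lambda$. For $u\in\mathcal D_q(\Omega)$ we get

$$\int_{\{\lambda>1/4\}}\Big(\frac\tau{1-\lambda}\Big)^{2\varepsilon}|u|^2\le CQ(u).\tag{31}$$

It remains to fill in the centers of the fibers. Poincaré's inequality, applied to a cut-off of a function $v$ on the disc $\{|w|<\rho\}$, gives

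$$\int_{|w|\le\rho/2}|v|^2\le C\int_{\rho/2<|w|<\rho}|v|^2+C\rho^2\int_{|w|<\rho}|v_{\bar w}|^2.$$

Apply this to the coefficients of $u$ on almost every fiber. Multiply by $\tau^{2\varepsilon}$, which is constant on fibers and satisfies $\rho^2\tau^{2\varepsilon}\le e$, and integrate over $G$. By the second term in (5), the estimate (31) then holds with the integral taken over all of $\Omega$. In view of (30), $\int\delta^{-2\varepsilon}|\chi u|^2\le CQ(u)$ for a cut-off $\chi$ supported near $0$. Now (7) gives the subelliptic estimate of order $\varepsilon$.

Finally, the disc $\{(z,t/2,0):h(z)<t/2\}$ lies in $\Omega\cap\{\delta<t\}$ and shrinks to $0$ with $t$. Its radius $r$ satisfies $r^{1/\varepsilon}=\frac t2(\log r^{-2})^\gamma$, so $r^2$ is comparable to $t^{2\varepsilon}(\log1/t)^{1-2\varepsilon}$. If $\lambda_t$ satisfies (2), then $\lambda_t-cM(t)|z|^2$ is subharmonic on this disc. The sub-mean value inequality gives $cM(t)r^2\le1$. This completes the proof of Theorem 2.

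*Proof of Corollary 3.* As in [15], section 4, we sum the family. With $\lambda_t$ from Theorem 1 (ii) and $j_0$ large, set

$$\lambda=\sum_{j\ge j_0}j^{-1-2\varepsilon}\lambda_{2^{-j}}.$$

The series converges uniformly. On $\{2^{-j-2}<\delta<2^{-j}\}$, the Hessian of the $j$-th term is at least $c\,j^{-2}2^{2\varepsilon j}$. This proves the first assertion. The second follows from the first and Theorem 1 (i).

*Proof of Corollary 4.* Add the functions that Corollary 3 provides for $\Omega_1,\dots,\Omega_m$. Since $\delta_\Omega=\min_j\delta_{\Omega_j}$ near $P$, the sum is bounded and plurisubharmonic on $\Omega\cap B$, for a small ball $B$ around $P$, and its Hessian is at least $c\,\delta_\Omega^{-2\varepsilon'}$. For $u\in\mathcal D_q(\Omega)$ and $\chi\in C_0^\infty(B)$, (5) on $\Omega\cap B$ gives $\int\delta_\Omega^{-2\varepsilon'}|\chi u|^2\le CQ(u)$. Then apply (7) on $\Omega$. Neither inequality requires any boundary regularity.

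*5. Further remarks*

*Remark 2:* Sarkar ([14], Theorem 1.4) estimates the extension of $u$ by zero on any bounded pseudoconvex domain, starting from a single weight. He allows logarithmic factors in the Hessian, and these reappear in the Sobolev norm. Since summing a family costs such a factor, this does not give the order $\varepsilon$ in Theorem 1 (i). For smooth boundaries, the estimate (1) in Theorem 1 (i) is Catlin's ([4], Theorem 2.2). Sobolev estimates on Lipschitz domains under other hypotheses are in [6] and [12]. Transverse holomorphic vector fields were used by Barrett [2] to obtain $W^{1/2}$ estimates for the Bergman projection on smooth domains; (13) is a related use of the radial field.

*Remark 3:* For $C^\infty$ boundaries, Khanh and Zampieri ([9], Theorem 1.4) derive from a subelliptic estimate of order $\varepsilon$ weights of rate $t^{-2\varepsilon'}$ for each $\varepsilon'<\varepsilon$, on neighborhoods that depend on $\varepsilon'$. So (4) improves the known rate in the smooth case too. Their proof builds on McNeal's lower bound for the Bergman metric [11]. The test function in Step 3, a linear function times a normalized kernel, comes from that work. High normal derivatives of square integrable holomorphic functions already appear in Catlin's proof of the necessity of finite type [3].

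*Remark 4:* The question whether compactness of $N_q$ passes to the intersection of two domains is studied in [1]. There, weights are not available in general, by [17]. Corollary 4 answers the corresponding question for subellipticity in degree $1$.

*Remark 5:* Theorem 1 (ii) needs the estimate in degree $1$; we do not obtain a converse from an estimate in a higher degree alone. The domains in Theorem 2 are not $C^\infty$, and we leave open whether (4) is also optimal among smooth domains.
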